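# Grötzsch's Conjecture Implies Seymour's Exact Conjecture and Vizing's Planar Graph Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seymour's Exact Conjecture says that the chromatic index of a planar multigraph equals its fractional chromatic index, rounded up. We prove that it is equivalent to its case of maximum degree 3, a conjecture of Grötzsch. Hence Grötzsch's conjecture implies Vizing's conjecture that simple planar graphs of maximum degree 6 are 6-edge-colorable. It also implies that the chromatic index of planar multigraphs can be computed in polynomial time.

Our reduction is quantitative. Together with the recent theorem on apex cubic graphs, it gives the predicted $k$-edge-coloring unconditionally, for every $k$, whenever the vertices of degree less than $k$ lie on at most three faces. The main tool is a recoloring lemma for packings of $T$-joins that holds in all graphs.

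## 1 Introduction

Computing the chromatic index $\chi'(G)$ of a graph is NP-hard [13]. For planar graphs, with or without parallel edges, its complexity is unknown.

**Question 1.1.** Is there a polynomial-time algorithm that computes the chromatic index of a planar graph?

Simple planar graphs of maximum degree $\Delta\ge 7$ are $\Delta$-edge-colorable [11, 18, 21, 22], and the case $\Delta\le 2$ is trivial. The four remaining values have been studied as separate problems. For $\Delta=3$, Goetze, Jungeblut and Ueckerdt [10] recognize in quadratic time the subgraphs of 2-connected planar cubic graphs, which are 3-edge-colorable by the Four-Color-Theorem [1]. As they point out, the whole case $\Delta=3$ would be settled by the following conjecture.

**Conjecture 1.2** (Grötzsch, see [19]). Every 2-connected planar graph with $\Delta\le 3$ that is not 3-edge-colorable has exactly one vertex of degree 2.

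For $\Delta\in\{4,5\}$ the problem has been suspected to be NP-complete [5]. For $\Delta=6$ it is expected to be trivial.

**Conjecture 1.3** (Vizing [21]). Every simple planar graph with $\Delta=6$ is 6-edge-colorable.

Both conjectures are special cases of a third. Write $e(X)$ for the number of edges with both ends in $X$. By Edmonds' theorem [9], the fractional chromatic index of $G$ is

$$\eta'(G)=\max\Big\{\Delta(G),\ \max_{X\subseteq V(G),\ |X|\ge 3\text{ odd}}\frac{2e(X)}{|X|-1}\Big\}.$$

It is a lower bound on $\chi'(G)$.

**Conjecture 1.4** (Seymour's Exact Conjecture [19]). Every planar graph $G$, possibly with parallel edges, satisfies $\chi'(G)=\lceil\eta'(G)\rceil$.

**Our Results.** We show that the whole difficulty lies in maximum degree 3.

**Theorem 1.5.**

1. Conjectures 1.2 and 1.4 are equivalent.
2. Conjecture 1.2 implies Conjecture 1.3.
3. If Conjecture 1.2 holds, then the chromatic index of planar graphs, with parallel edges allowed, can be computed in polynomial time.
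4. Let $G$ be a plane graph and $k\ge\eta'(G)$ an integer. If the vertices of degree less than $k$ lie on the boundaries of at most three faces, then $G$ is $k$-edge-colorable.

We do not prove Conjecture 1.2, so Question 1.1 and Conjecture 1.3 remain open. However, neither needs any further work beyond the subcubic case. In particular, the suspected NP-completeness for $\Delta\in\{4,5\}$ would refute Conjecture 1.2 unless $\mathrm P=\mathrm{NP}$. Statement 4 assumes no conjecture.

All four statements follow from one reduction.

**Theorem 1.6.** Let $k$ and $t\ge 3$ be integers, and let $G$ be an $n$-vertex plane graph with $\eta'(G)\le k<\chi'(G)$. Suppose that the vertices of degree less than $k$ lie on the boundaries of at most $t$ faces. Then Conjecture 1.2 has a simple counterexample with at most $n$ vertices, at most $t$ of which have degree 2.

The proof of Theorem 1.6 is self-contained and uses no computer. Section 3 proves the recoloring lemma. Section 4 uses it to show that minimal counterexamples have neither parallel edges nor triangles. Planarity enters only in Section 5.

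**Previous Results.** Conjecture 1.4 was proved for series-parallel graphs by Seymour [20], and for graphs with no $K_{3,3}$ minor and no $K_5-e$ minor by Marcotte [15]. When $\eta'(G)>\Delta(G)$, it follows from the Goldberg–Seymour conjecture, proved by Chen, Jing and Zang [3].

For $k$-regular planar graphs with $\eta'=k$, the case $k=3$ is the Four-Color-Theorem. Guenin [12] settled $k=4,5$, and Dvořák, Kawarabayashi and Král' [8] settled $k=6$. The cases $k=7$ and $k=8$ are due to Chudnovsky, Edwards, Kawarabayashi and Seymour [6] and to Chudnovsky, Edwards and Seymour [7]. All of these are special cases of Statement 4. For that statement, and only there, we use the following computer-assisted result.

**Theorem 1.7** (Inoue, Kawarabayashi, Matsuo, Miyashita, Mohar and Sonobe [14, Theorem 1.4]). If a 2-connected cubic graph has a vertex whose deletion leaves a planar graph, then it is 3-edge-colorable.

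Our framework comes from Guenin [12], see also [8]. He works with $T$-joins, uses induction on the number of colors, and considers colorings in which one edge carries two extra colors. In a minimal counterexample each color class is then obstructed by a cut, called a *mate*. In [6, 7, 8, 12], mates provide the input to a discharging argument for one value of $k$. Our new step shows that, if the overloaded edge has a parallel edge, Kempe changes destroy all mates of one color.

The reductions along tight cuts, by splitting off, and by switching on a 4-cycle are standard in this line of work. Lemmas 4.2 and 4.3 are analogous to the reducibility of short cycles for nowhere-zero 4-flows [2].

## 2 Preliminaries

Graphs are finite and may have parallel edges. They have no loops, and loops created by identifying vertices are deleted. For $X\subseteq V(H)$, the *cut* $\delta_H(X)$ is the set of edges with exactly one end in $X$, and $d_H(X)=|\delta_H(X)|$. The set $X$ is *non-trivial* if both $X$ and its complement have at least two vertices. We write $H+j\,uv$ for $H$ with $j$ additional edges between $u$ and $v$. A *trail* is a walk that repeats no edge.

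**Grafts.** Let $T\subseteq V(H)$ have even size. A *$T$-join* is an edge set whose vertices of odd degree are exactly those of $T$. A set $X$ is *$T$-odd* if $|X\cap T|$ is odd. A $T$-join has an odd number of edges in $\delta_H(X)$ if and only if $X$ is $T$-odd.

For $k\ge1$, the pair $(H,T)$ is a *$k$-graft* if

- **(G1)** $\deg_H(x)\equiv k \pmod 2$ for all $x\in T$, and all other degrees are even;
- **(G2)** $d_H(X)\ge k$ for every $T$-odd set $X$.

We regard $k$ as part of the data. Condition (G1) gives $d_H(X)\equiv k|X\cap T|\pmod 2$ for all $X$. In particular, a pair satisfying (G1) for $k=3$ is a 3-graft if and only if it has no cut of size 1.

A *coloring* of a $k$-graft is a partition of its edges into $k$ $T$-joins. For a coloring to exist, it suffices to find $k$ disjoint $T$-joins. Indeed, by (G1) the remaining edges form a subgraph with even degrees, which can be added to any one of them.

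For $k\ge 2$, a $T$-join $J$ is *removable* if $(H-J,T)$ is a $(k-1)$-graft. Here (G1) is automatic, so only (G2) has to be checked. Every class of a coloring is removable.

**Adding an Apex.** Let $G$ be a graph with $\Delta(G)\le k$. Add a vertex $z$ and join it to each $x\in V(G)$ by $k-\deg_G(x)$ edges. Call the result $H$, and let $T$ be whichever of $V(G)$ and $V(G)\cup\{z\}$ has even size. We call $(H,T)$ the *$k$-completion* of $G$.

**Observation 2.1.** The $k$-completion of $G$ is a $k$-graft if and only if $\eta'(G)\le k$. In that case it is colorable if and only if $G$ is $k$-edge-colorable.

*Proof.* For $X\subseteq V(G)$ we have $d_H(X)=k|X|-2e(X)$. Taking $X=V(G)$ gives (G1) at $z$, and (G1) clearly holds elsewhere. In (G2) we may assume $z\notin X$. The condition then reads $2e(X)\le k(|X|-1)$ for all $X$ of odd size.

In a coloring of $(H,T)$, each vertex of $G$ has degree $k$ and sees all $k$ colors. So the coloring is proper on $G$. Conversely, a proper coloring of $G$ extends to $(H,T)$ by giving the edges between $x$ and $z$ the colors missing at $x$. ∎

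## 3 Removable $T$-Joins from Parallel Edges

In general, a $k$-graft need not have a removable $T$-join [17]. In this section we prove a sufficient condition, which makes no assumption of planarity.

**Proposition 3.1.** Let $(H,T)$ be a $k$-graft with $k\ge2$, and let $u$ and $v$ be joined by $m\ge 2$ edges. If the $k$-graft $(H+2uv,T)$ is colorable, then $(H,T)$ has a removable $T$-join.

**Overview.** A color class of $H+2uv$ can fail to be removable from $H$ only because of a small cut between $u$ and $v$. We rule out such cuts with an augmenting path from $u$ to $v$ that avoids this color. The path is made of two-colored pieces, and we clear the color from one piece at a time by Kempe changes. If a change interferes with an earlier piece, it gives a shortcut.

*Proof of Proposition 3.1.* Fix a coloring of $H+2uv$. If two $uv$-edges have the same color, deleting them gives a coloring of $H$, and we are done. So assume that the $uv$-edges have $m+2\ge4$ distinct colors. Call these colors *central* and the other $k-m-2$ colors *lateral*. We name the colors so that $1,2,3,4$ are central.

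Let $F$ be $H$ without its $uv$-edges. A *state* is a partition $(J_1,\dots,J_k)$ of $E(F)$ in which $J_\alpha$ is a $(T\triangle\{u,v\})$-join for central $\alpha$, and a $T$-join for lateral $\alpha$. Our coloring restricts to a state. Every state has the following properties.

- **(S1)** If $\alpha\neq\beta$ are central, then all degrees in $J_\alpha\cup J_\beta$ are even. Exchanging $\alpha$ and $\beta$ on any set of components of this subgraph gives another state.
- **(S2)** If $\alpha$ is central and $\beta$ is lateral, then $u$ and $v$ are the vertices of odd degree in $J_\alpha\cup J_\beta$. Hence every trail in this subgraph that starts at $u$, or ends at $v$, extends to a trail from $u$ to $v$.

A *link from $x$ to $y$* in a state has a *type* $\{\alpha,\beta\}$, where $\alpha$ is central and $\beta\ne\alpha$. It consists of a trail $W$ in $J_\alpha\cup J_\beta$ of one of three kinds:

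- **(a)** $\beta$ is central, and $W$ is a path from $x$ to $y$, possibly without edges.
- **(b)** $\beta$ is lateral, and $W$ is a closed trail through $x$ and $y$.
- **(c)** $\beta$ is lateral, and $W=w_0\dots w_h$ is a trail from $u$ to $v$, with chosen indices $i\le j$ such that $y=w_i$ and $x=w_j$.

So a link of kind (c) runs backwards along its trail. Its *initial part* is $w_0\dots w_j$ and its *final part* is $w_i\dots w_h$. For kinds (a) and (b), both parts are all of $W$. The *weight* $\omega(L)$ of a link $L$ is the number of edges of $W$ for kind (a), and $0$ otherwise.

A link $L$ from $x$ to $y$ has the following properties.

- **(L1)** For every vertex $p$ of its initial part, there is a link of the same type from $x$ to $p$. For every vertex $q$ of its final part, there is a link of the same type from $q$ to $y$.
- **(L2)** Let $\pi$ be a permutation of the colors that fixes all lateral colors. Suppose that a second state colors the initial part of $L$, or the final part of $L$, by applying $\pi$ to the old colors. Then the second state has a link from $x$ to $y$ of the same weight, whose type is the image of the old type under $\pi$.

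Property (L1) is immediate, and so is (L2) for kinds (a) and (b). For kind (c), either part visits $y$ no later than $x$, and by (S2) it extends to a trail from $u$ to $v$ in the second state.

A *chain* is a sequence of links $L_1,\dots,L_\ell$ such that $L_i$ goes from $x_{i-1}$ to $x_i$, where $x_0=u$ and $x_\ell=v$, and the types of any two consecutive links share a central color.

**Claim 3.2.** Every state has a chain.

*Proof.* Let $U$ consist of $u$ and all vertices that can be reached from $u$ by a sequence of links whose types contain color 1. Suppose that $v\notin U$.

An edge of central color is such a link in both directions, so no such edge leaves $U$. For a lateral color $\beta$, decompose $J_1\cup J_\beta$ into a trail from $u$ to $v$ and closed trails. By (b), none of the closed trails has an edge leaving $U$. By (c), the trail from $u$ to $v$ never returns to $U$ after leaving it. So exactly one edge of color $\beta$ leaves $U$. Therefore

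$$d_H(U)=m+(k-m-2)=k-2.$$

The set $J_1$ together with one $uv$-edge is a $T$-join with exactly one edge in $\delta_H(U)$. Thus $U$ is $T$-odd, which contradicts (G2). ◁

**Claim 3.3.** Some state has a chain in which no type contains color 4.

*Proof.* Among all states and all their chains, make the following choices in order.

1. Minimize $\ell$.
2. Minimize $(\omega(L_\ell),\omega(L_{\ell-1}),\dots,\omega(L_1))$ lexicographically.
3. Maximize the first index $i$ such that the type of $L_i$ contains 4, where $i=\ell+1$ if there is none.

Suppose that $i\le\ell$. If $i=1$, choose $\beta\in\{1,2,3\}$ outside the type of $L_1$. If $i\ge2$, choose $\beta\in\{1,2,3\}$ outside the type of $L_{i-1}$. In the second case $L_i$ has type $\{\alpha,4\}$, where $\alpha$ is the central color that it shares with $L_{i-1}$, and so $L_i$ is of kind (a). In both cases $\beta$ is not in the type of $L_i$.

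Let $S$ be the union of those components of $J_\beta\cup J_4$ that contain an edge of the final part of one of $L_i,\dots,L_\ell$.

First assume that $S$ contains no edge of the initial parts of $L_1,\dots,L_{i-1}$. Exchange $\beta$ and 4 on $S$. Apply (L2) to the initial parts of $L_1,\dots,L_{i-1}$ with the identity, and to the final parts of $L_i,\dots,L_\ell$ with the transposition of $\beta$ and 4. We obtain links in the new state with the same ends and weights. They form a chain, since for $i\ge2$ the links in positions $i-1$ and $i$ still share $\alpha$. None of the first $i$ types now contains 4, contradicting choice 3.

Hence some component $Y$ of $J_\beta\cup J_4$ contains an edge $f$ of the initial part of a link $L_r$ with $r<i$, and an edge $g$ of the final part of a link $L_s$ with $s\ge i$. The type of $L_{i-1}$ contains neither $\beta$ nor 4, so $r\le i-2$.

Let $p$ be an end of $f$ and $q$ an end of $g$. If $L_s$ is of kind (a), let $q$ be the end closer to $x_s$ along $L_s$. Replace $L_r,\dots,L_s$ by three links:

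- a link from $x_{r-1}$ to $p$ of the type of $L_r$, given by (L1);
- a path in $Y$ from $p$ to $q$, with type $\{\beta,4\}$;
- a link from $q$ to $x_s$ of the type of $L_s$, given by (L1), which for kind (a) is the subpath of $L_s$.

The first two types share the color of $f$, and the last two share the color of $g$. Both colors are central, so we obtain a chain. It has $\ell-(s-r-2)$ links. By choice 1, we have $r=i-2$ and $s=i$.

Thus the links after position $i$ are unchanged. The link $L_i$ is of kind (a), and it has been replaced by a subpath that omits $g$. This contradicts choice 2. ◁

Take a state and a chain as in Claim 3.3. Let $J$ consist of $J_4$ and one $uv$-edge. Then $J$ is a $T$-join of $H$, and the next claim finishes the proof.

**Claim 3.4.** The $T$-join $J$ is removable.

*Proof.* Let $X$ be $T$-odd. If $X$ does not separate $u$ from $v$, then every color occurs in $\delta_F(X)$, and so $d_{H-J}(X)\ge k-1$.

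Otherwise we may assume that $u\in X$ and $v\notin X$. The cut $\delta_{H-J}(X)$ contains $m-1$ edges between $u$ and $v$, and at least one edge of each lateral color. This accounts for $k-3$ edges. Its size has the parity of $k-1$, so it suffices to show that it contains a further edge.

Suppose not. Then $\delta_F(X)$ has exactly one edge of each lateral color, and no edge of a central color other than 4. Consider a link of our chain from some $x\in X$ to $y$.

- In kind (a), the path has no edge in the cut.
- In kind (b), the closed trail has at most one edge in the cut, and hence none.
- In kind (c), the trail starts in $X$ and crosses the cut exactly once, so its initial part lies in $X$.

In each case $y\in X$. Following the chain from $u$ gives $v\in X$, a contradiction. ◁ ∎

## 4 Minimal Counterexamples in a Minor-Closed Class

Throughout this section, $\mathcal C$ is a class of graphs closed under taking minors and duplicating edges. A *counterexample* is a $k$-graft $(H,T)$, for any $k\ge 1$, that has $H\in\mathcal C$ and is not colorable. It is *minimal* if $(|V(H)|,k)$ is lexicographically smallest.

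The number of edges plays no role in this definition. So if a modification of a minimal counterexample keeps the vertex set and $k$, and is still a counterexample, then it is again minimal.

**Lemma 4.1.** Let the $k$-graft $(H,T)$ be a minimal counterexample. Then $H$ is connected, $k\ge3$, and no $T$-join is removable. Moreover, $d_H(X)\ge k+2$ for every non-trivial $T$-odd set $X$.

*Proof.* By (G2), every component of $H$ contains an even number of vertices of $T$, and so it forms a $k$-graft. Thus $H$ is connected by minimality.

If $k=1$, then $E(H)$ is a $T$-join. If $k=2$, then the connected graph $H$ has a $T$-join, and its complement is another one. So $k\ge3$.

If $J$ is removable, then $(H-J,T)$ is colorable by the minimality of $k$. Adding the class $J$ colors $(H,T)$, a contradiction.

Finally, let $X$ be non-trivial and $T$-odd with $d_H(X)<k+2$. By parity, $d_H(X)=k$. Some component of $H[X]$ is $T$-odd, and by (G2) it is incident with all edges of $\delta_H(X)$. As $H$ is connected, this component is all of $H[X]$. Likewise $H-X$ is connected.

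Contracting either side to a single vertex, placed in $T$, therefore gives a smaller $k$-graft in $\mathcal C$. Both of these grafts are colorable, and both colorings use each color exactly once on $\delta_H(X)$. After renaming colors, they combine to a coloring of $(H,T)$, a contradiction. ∎

**Lemma 4.2.** A minimal counterexample has no parallel edges.

*Proof.* Suppose that $u$ and $v$ are joined by at least two edges. Contract $uv$, and put the new vertex in $T$ if and only if exactly one of $u,v$ was in $T$. The result is a smaller $k$-graft in $\mathcal C$, so it is colorable.

Viewed in $H$, each color class is a $T$-join or becomes one after adding a $uv$-edge. Hence $H+2k\,uv$ contains $k$ disjoint $T$-joins and is colorable. So there is a $j\ge0$ such that $H+2j\,uv$ is not colorable but $H+(2j+2)uv$ is. The former is a minimal counterexample. By Proposition 3.1 it has a removable $T$-join, contradicting Lemma 4.1. ∎

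Next we replace a triangle by a star with double edges. The new graph may lie outside $\mathcal C$. This does no harm, since Proposition 3.1 holds for all graphs.

**Lemma 4.3.** A minimal counterexample has no triangle.

*Proof.* Suppose that $xyv$ is a triangle. Obtain $H_1$ from $H$ by deleting $xy$ and duplicating $xv$ and $yv$. No degree changes parity and no cut becomes smaller, so $(H_1,T)$ is a $k$-graft. It lies in $\mathcal C$, has the same vertices as $H$, and has parallel edges. By Lemma 4.2 it is colorable.

Obtain $H_2$ from $H$ by deleting the three edges of the triangle and adding a vertex $u\notin T$, joined by two edges to each of $x$, $y$ and $v$. A cut that splits $\{x,y,v\}$ contains two edges of the triangle in $H$. In $H_2$ it contains at least two edges at $u$, on whichever side $u$ lies. So $(H_2,T)$ is a $k$-graft.

In a coloring of $H_1$, replace each of the four edges between $v$ and $\{x,y\}$ by a path of length two through $u$ in the same color. This gives a coloring of $H_2+2uv$. By Proposition 3.1, $(H_2,T)$ has a removable $T$-join $J_2$.

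Deleting two parallel edges from a removable $T$-join keeps it removable. So we may assume that $J_2$ has either no edge at $u$, or exactly two edges $up$ and $uq$ with $p\ne q$. In the first case let $J=J_2$. In the second case obtain $J$ by replacing $up$ and $uq$ with $pq$. Then $J$ is a $T$-join of $H$.

Let $X\subseteq V(H)$ be $T$-odd, and place $u$ on the side that contains at least two of $x,y,v$. We claim that the resulting cut of $H_2-J_2$ has size $d_{H-J}(X)$. This is clear if $x,y,v$ are all on one side. If one of them, say $w$, is alone on its side, then the number of triangle edges at $w$ outside $J$ equals the number of $uw$-edges outside $J_2$. This proves the claim.

Thus $d_{H-J}(X)\ge k-1$, and $J$ is removable. This contradicts Lemma 4.1. ∎

For $k=4$ we need one more configuration.

**Lemma 4.4.** Let $(H,T)$ be a minimal counterexample with $k=4$, and let $u,v\in T$ have degree 4. Then $H$ does not contain 4-cycles $puvq$ and $p'uvq'$ with $p\ne p'$.

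*Proof.* Suppose that it does. Obtain $H'$ by deleting $pu$ and $vq$ and duplicating $uv$ and $pq$. All degrees stay the same, and

$$d_{H'}(X)-d_H(X)=\begin{cases}2&\text{if $X$ separates $\{p,u\}$ from $\{v,q\}$},\\-2&\text{if $X$ separates $\{u,v\}$ from $\{p,q\}$},\\0&\text{otherwise.}\end{cases}\tag{1}$$

In the second case $X$ is non-trivial. So $(H',T)$ is a 4-graft by Lemma 4.1, and it has a coloring by Lemma 4.2.

Let $M$ be the color class of one $uv$-edge. It has exactly one edge at $u$ and at $v$. It contains no $pq$-edge, since otherwise we could exchange its edges $uv,pq$ for $pu,vq$ and obtain a coloring of $H$. Hence we may view $M$ as a $T$-join of $H$ with $uv\in M$ and $pq\notin M$.

The graph $H'-M$ has no cut of size 1. By (1), every cut of size 1 in $H-M$ therefore separates $\{p,u\}$ from $\{v,q\}$, and so it consists of $pq$. Since $M$ is not removable from $H$, there is such a cut $\delta_{H-M}(X)$, say with $p,u\in X$.

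The edges $p'u$ and $vq'$ lie in $H-M$ and differ from $pq$. Thus $p'\in X$ and $q'\notin X$. As $p'\ne p$, the edge $p'q'$ belongs to $M$. Consequently

$$M'=\big(M\setminus\{uv,p'q'\}\big)\cup\{p'u,vq'\}$$

is a $T$-join of $H$.

The only bridge of $H-M$ is $pq$. So in $H-M$, the edge $p'u$ lies on a cycle inside $X$, and $vq'$ lies on a cycle outside $X$. Replacing these two edges by $uv$ and $p'q'$ merges the two cycles into a cycle of $H-M'$ through $p',u,v,q'$.

A cut of size 1 in $H-M'$ must therefore have these four vertices on one side. It would then be a cut of size 1 in $H-M$ that does not separate $u$ from $v$, and there is no such cut. Thus $M'$ is removable, contradicting Lemma 4.1. ∎

## 5 Reduction to Subcubic Planar Graphs

Let $\mathcal A_t$ be the class of graphs that arise from a planar graph $P$ by identifying a non-empty set $Z$ of at most $t$ vertices into one vertex $z$. We may assume that $Z$ is independent in $P$.

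Deletions, duplications and contractions can be carried out in $P$, and deleting $z$ leaves a planar graph. So $\mathcal A_t$ is closed under taking minors and duplicating edges. Note also that $H\in\mathcal A_t$ whenever $H-z$ is planar and $\deg_H(z)\le t$, since we may split $z$ into vertices of degree 1.

*Proof of Theorem 1.6.* Put a new vertex into each of the given faces of $G$. Join each vertex $x$ of degree less than $k$, by $k-\deg_G(x)$ edges, to the new vertex in one incident face. The result is planar, so the $k$-completion of $G$ lies in $\mathcal A_t$. By Observation 2.1, it is a counterexample with $n+1$ vertices.

Among the minimal counterexamples in $\mathcal A_t$, choose $(H,T)$ with the fewest edges. From now on $k$ denotes its number of colors. Fix $P$, $Z$ and $z$ as in the definition of $\mathcal A_t$, together with a plane embedding of $P$. Let $G'=H-z$. This is a plane graph with $n'\le n$ vertices. By Section 4, we have $k\ge3$, and $H$ is connected, simple and triangle-free.

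To *split off* two edges $xp$ and $xq$ means to replace them by one new edge $pq$.

**Claim 5.1.** If splitting off two edges at a vertex $x$ gives a graph in $\mathcal A_t$, then $x\in T$ and $\deg_H(x)=k$.

*Proof.* Suppose not, and let the edges be $xp$ and $xq$. We have $p\ne q$ because $H$ is simple. Splitting off preserves (G1). It changes only the sizes of the cuts that separate $x$ from both $p$ and $q$, and it lowers these by two.

Such a cut is either $\delta_H(\{x\})$ or the cut of a non-trivial set. If its sides are $T$-odd, then it has size at least $k+2$ in $H$, by our assumption or by Lemma 4.1. So we obtain a $k$-graft in $\mathcal A_t$ with the same vertices and fewer edges, and this graft is colorable. Giving $xp$ and $xq$ the color of the new edge colors $(H,T)$, a contradiction. ◁

Every vertex $x\ne z$ has degree at least 2, by connectivity, (G1) and (G2). Splitting off two edges that are consecutive around $x$ in $P$ preserves planarity. By Claim 5.1, every vertex other than $z$ lies in $T$ and has degree $k$. In other words, $(H,T)$ is the $k$-completion of $G'$.

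If $\deg_H(z)>t$, then some vertex of $Z$ has at least two edges in $P$. We can split off two consecutive ones, so Claim 5.1 gives $\deg_H(z)=k$. Hence

$$\deg_H(z)\le\max\{k,t\}.\tag{2}$$

Since $H$ is simple, every vertex of $G'$ has degree $k-1$ or $k$ in $G'$. In particular $n'\ge3$. As $G'$ is simple, planar and triangle-free, it has at most $2n'-4$ edges. Thus $k-1<4$, that is, $k\in\{3,4\}$.

**Claim 5.2.** We have $k=3$.

*Proof.* Suppose that $k=4$. Then $\deg_H(z)=4n'-2|E(G')|\ge8$, and so $\deg_H(z)\le t$ by (2). The neighbors of $z$ are the vertices of degree 3 in $G'$.

Suppose that two of them, $p$ and $q$, lie on a common face of $G'$. Then $G'+pq$ is planar, so splitting off $zp$ and $zq$ gives a graph in $\mathcal A_t$. This contradicts Claim 5.1. Hence each face of $G'$ is incident with at most one vertex of degree 3.

The boundary of every face $f$ of $G'$ contains a cycle. So its total length $|f|$ is at least 4, with equality only if it is a 4-cycle. By Euler's formula,

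$$\sum_{x\in V(G')}(\deg_{G'}(x)-4)+\sum_f(|f|-4)\le-8.$$

If every vertex of degree 3 were incident with a face of length at least 5, then these faces would be distinct and the left side would be non-negative. So some vertex $u$ of degree 3 is incident only with faces bounded by 4-cycles.

Let $p,v,p'$ be the neighbors of $u$ in $G'$. The faces on the two sides of $uv$ give 4-cycles $puvq$ and $p'uvq'$. This contradicts Lemma 4.4. ◁

By Observation 2.1, the simple subcubic planar graph $G'$ is not 3-edge-colorable. Colorings of its blocks could be combined by renaming colors, so some block $B$ is not 3-edge-colorable. This block is 2-connected and has at most $n$ vertices.

The vertices of degree 2 in $B$ correspond bijectively to the edges of $\delta_H(V(B))$. Their number is not 1, because a 3-graft has no cut of size 1. So $B$ is a counterexample to Conjecture 1.2.

Each edge of $\delta_H(V(B))$ either ends at $z$ or, as $G'$ is subcubic, is a bridge of $G'$. The parts of $G'$ that these bridges separate from $B$ are pairwise disjoint. Each part contains a neighbor of $z$, again because $H$ has no cut of size 1. Therefore $B$ has at most $\deg_H(z)$ vertices of degree 2. By (2), this is at most $t$. ∎

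*Proof of Theorem 1.5.*

*Statement 1.* If $G$ violates Conjecture 1.4, apply Theorem 1.6 with $k=\lceil\eta'(G)\rceil$ and $t=\max\{3,|V(G)|\}$. This gives a counterexample to Conjecture 1.2.

Conversely, assume Conjecture 1.4, and let $G$ be 2-connected, planar, subcubic and not 3-edge-colorable. Then $\eta'(G)>3$, so some set $X$ of odd size at least 3 satisfies $3|X|-2e(X)<3$. By parity,

$$1=3|X|-2e(X)=d_G(X)+\sum_{x\in X}(3-\deg_G(x)).$$

As $G$ is 2-connected, this forces $X=V(G)$. Hence exactly one vertex has degree 2.

*Statement 2.* In a simple planar graph, $e(X)\le3|X|-6$ whenever $|X|\ge3$. So $\Delta(G)=6$ implies $\eta'(G)=6$, and Statement 1 applies.

*Statement 3.* Assume that $G$ has an edge. By Statement 1 and Observation 2.1, $\chi'(G)$ is the least $k\ge\Delta(G)$ for which the $k$-completion satisfies (G2). This value is at most $|E(G)|$. For each $k$ we can test (G2) in polynomial time, since the algorithm of Padberg and Rao [16] finds a $T$-odd set $X$ minimizing $d_H(X)$.

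*Statement 4.* Suppose that the statement fails. By Theorem 1.6 with $t=3$, there is a simple 2-connected subcubic planar graph $B$ that is not 3-edge-colorable and has zero, two or three vertices of degree 2.

If there are three, join them to a new vertex. If there are two, join them by a matching to the two vertices of degree 2 in a new copy of $K_4-e$. If there are none, keep $B$. In each case we obtain a 2-connected cubic supergraph of $B$ that is planar after deleting one vertex. It is 3-edge-colorable by Theorem 1.7, a contradiction. ∎

## 6 Discussion and Open Problems

The main open problem is Conjecture 1.2, whose proof would now settle Question 1.1 and Conjectures 1.3 and 1.4 as well. Partial results also transfer. By Theorem 1.6, a proof for graphs with at most $t$ vertices of degree 2 would extend Statement 4 of Theorem 1.5 to $t$ faces. Likewise, the computer search of Chen and Shan [4] shows that Conjecture 1.2 has no simple counterexample on at most 24 vertices. So Conjecture 1.4 holds for all planar graphs of order at most 24, with arbitrary edge multiplicities.

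Statement 3 gives the value of $\chi'(G)$ but not a coloring. Can an optimal edge-coloring of a planar graph be found in polynomial time, given an algorithm that finds the colorings promised by Conjecture 1.2?

Finally, Sections 3 and 4 apply to every minor-closed class, for example to the graphs with no Petersen minor. For that class, the colorability of 3-grafts is Tutte's 4-flow conjecture. The colorability of $k$-grafts for all odd $k$ is a conjecture of Conforti and Johnson, see [8]. By Lemmas 4.2 and 4.3, a minimal non-colorable graft in this class is simple and triangle-free. Does the first of these conjectures imply the second?

## References

[1] K. Appel and W. Haken. Every planar map is four colorable. Part I: Discharging. Part II (with J. Koch): Reducibility. *Illinois J. Math.* 21:429–567, 1977.

[2] P. A. Catlin. Double cycle covers and the Petersen graph. *J. Graph Theory* 13:465–483, 1989.

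[3] G. Chen, G. Jing, and W. Zang. Proof of the Goldberg–Seymour conjecture on edge-colorings of multigraphs. *J. Comb. Optim.* 50(3):23, 2025.

[4] L. Chen and S. Shan. A characterization of edge-chromatic 3-critical graphs. arXiv:2606.27131, 2026.

[5] M. Chrobak and T. Nishizeki. Improved edge-coloring algorithms for planar graphs. *J. Algorithms* 11:102–116, 1990.

[6] M. Chudnovsky, K. Edwards, K. Kawarabayashi, and P. Seymour. Edge-colouring seven-regular planar graphs. *J. Combin. Theory Ser. B* 115:276–302, 2015.

[7] M. Chudnovsky, K. Edwards, and P. Seymour. Edge-colouring eight-regular planar graphs. *J. Combin. Theory Ser. B* 115:303–338, 2015.

[8] Z. Dvořák, K. Kawarabayashi, and D. Král'. Packing six $T$-joins in plane graphs. *J. Combin. Theory Ser. B* 116:287–305, 2016.

[9] J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. *J. Res. Nat. Bur. Standards* 69B:125–130, 1965.

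[10] M. Goetze, P. Jungeblut, and T. Ueckerdt. Recognition complexity of subgraphs of $k$-connected planar cubic graphs. arXiv:2401.05892, 2024.

[11] S. Grünewald. *Chromatic Index Critical Graphs and Multigraphs.* PhD thesis, Universität Bielefeld, 2000.

[12] B. Guenin. Packing $T$-joins and edge colouring in planar graphs. Manuscript.

[13] I. Holyer. The NP-completeness of edge-coloring. *SIAM J. Comput.* 10:718–720, 1981.

[14] Y. Inoue, K. Kawarabayashi, R. Matsuo, A. Miyashita, B. Mohar, and T. Sonobe. Three-edge-coloring apex cubic graphs. arXiv:2608.22870, 2026.

[15] O. Marcotte. Optimal edge-colourings for a class of planar multigraphs. *Combinatorica* 21:361–394, 2001.

[16] M. W. Padberg and M. R. Rao. Odd minimum cut-sets and $b$-matchings. *Math. Oper. Res.* 7:67–80, 1982.

[17] R. Rizzi. Indecomposable $r$-graphs and some other counterexamples. *J. Graph Theory* 32:1–15, 1999.

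[18] D. P. Sanders and Y. Zhao. Planar graphs of maximum degree seven are class I. *J. Combin. Theory Ser. B* 83:201–212, 2001.

[19] P. D. Seymour. On Tutte's extension of the four-colour problem. *J. Combin. Theory Ser. B* 31:82–94, 1981.

[20] P. D. Seymour. Colouring series-parallel graphs. *Combinatorica* 10:379–392, 1990.

[21] V. G. Vizing. Critical graphs with given chromatic class (in Russian). *Diskret. Analiz* 5:9–17, 1965.

[22] L. Zhang. Every planar graph with maximum degree 7 is of class 1. *Graphs Combin.* 16:467–495, 2000.
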